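# Time-Asymptotic Stability of Riemann Solutions for General Hyperbolic–Parabolic Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** The stability of generic weak Riemann solutions was established in [KVW2] for the Navier–Stokes–Fourier equations. This paper proves it for general $d\times d$ systems with a convex entropy and a possibly degenerate viscosity, including magnetohydrodynamics. Shocks, rarefaction waves and contact discontinuities may occur in any of the families, and the contact curves need not be straight. The data are the sum of a function of small variation and a small $L^2$ function, with no localization. Precisely, we show that the solution converges uniformly, up to shifts, to the viscous wave pattern determined by its end states.

**Keywords:** hyperbolic–parabolic system, Riemann problem, viscous shock, rarefaction wave, diffusion wave

**AMS:** 35L65, 35B40, 35B35, 76N10

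## 1. Introduction

Consider a system of $d$ viscous conservation laws on the line,
$$u_t+f(u)_x=(B(u)u_x)_x,\qquad u(0,x)=u_0(x),\qquad u_0(\pm\infty)=u_\pm. \tag{1.1}$$
Here $f$ and $B$ are smooth near $0\in\mathbb R^d$, $f(0)=0$ and $A=f'$. A superscript $0$ denotes the value at $u=0$. We make the following standard assumptions.

- **(H1)** $A$ has eigenvalues $\lambda_1<\dots<\lambda_d$ with eigenvectors $r_i$. Each field is genuinely nonlinear ($\nabla\lambda_i\cdot r_i>0$) or linearly degenerate ($\nabla\lambda_i\cdot r_i\equiv0$).
- **(H2)** There is an entropy $\mathsf E$ with $\mathsf E''>0$, $\mathsf E''A$ symmetric and $\mathsf E'(0)=0$. For a splitting $u=(u^I,u^{II})$, whose first block may be empty, the variable $V=\mathsf E'(u)$ satisfies $B(u)u_x=(0,\mathsf b(u)V^{II}_x)$ with $\mathsf b+\mathsf b^T>0$.
- **(H3)** $B^0r_i^0\ne0$ for all $i$.
- **(H4)** If the $i$-th field is genuinely nonlinear, then $B^0\xi=0$ and $((A^0-\lambda_i^0)\xi)^I=0$ imply $\xi=0$.

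Conditions (H2) and (H3) are those of Kawashima and Shizuta [KS]. Condition (H4) says that the travelling wave equation is not singular. We normalize the eigenvectors so that $l_i=r_i^T\mathsf E''$ satisfies $l_ir_j=\delta_{ij}$. Then $\beta_i=l_iBr_i>0$ by (H2) and (H3).

One expects the solution to approach a viscous version of the Riemann solution with data $u_\pm$. For a single equation this goes back to [IO]. For systems the theory was first developed one wave at a time. We refer to [Go, SX, MZ] for shocks, to [MN, SZ, HHLX] for rarefaction waves, and to [LX, HXY] for contact discontinuities.

Composite patterns are harder, because the methods for different waves do not fit together. Several shocks were studied in [Liu], shocks with contact discontinuities in [Ze], and rarefaction waves with a contact discontinuity in [HLM]. A shock together with a rarefaction wave was first treated by Kang, Vasseur and Wang [KVW1], who then settled the generic Riemann solution of the Navier–Stokes–Fourier equations [KVW2]. There are now versions for other gas models [GLWX, HK] and with decay rates [Ch]. For general systems, Meng [Me] treated a shock of the first family combined with a shock or a rarefaction wave of the last. When $B=I$ and the data have small variation, the theory of Bianchini and Bressan [BB] gives $L^1_{\rm loc}$ convergence in the variable $x/t$, which does not resolve the layers.

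In the results on uniform convergence that combine shocks with rarefaction waves, the shocks belong to the extreme families and the contact curves are straight. The weighted entropy contraction behind them fails, at the inviscid level, for some intermediate shocks of magnetohydrodynamics [KV]. To our knowledge the general case has remained open, even for $B=I$. We settle it for all data of the form
$$u_0=z_0+w_0,\qquad \|z_0\|_{L^\infty}+{\rm TV}(z_0)+\|w_0\|^2+\|u_{0x}\|_{H^2}^2\le\delta\ll1. \tag{1.2}$$

Our starting point is the method of Huang, Wang, Wang and Yang [HWWY] for the diffusion limit of the Boltzmann equation. They build a profile from a scalar nonlinear diffusion equation and add corrections which remove the errors that are not integrable in time. They then use the monotone profile as a weight in characteristic variables, which yields a dissipation for the transversal components; see also [Go, HXY].

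We apply this to all families at once. The profile consists of $2d$ monotone waves, each governed by a scalar diffusion equation. The weights give no dissipation for the component that travels with a wave, so we let this component correct the local speed of the wave. This damps it at any rate we choose, and it only rearranges the variation of the wave.

Two further ideas are borrowed. The use of a center manifold with a variable speed comes from [BB]. Comparing a solution in relative entropy with a BV function whose waves it moves comes from [CKrV, CKaV], where finitely many fronts are shifted rigidly.

Section 2 constructs the profile and states the main theorem. Section 3 contains the a priori estimates, and Section 4 identifies the large-time limit.

**Notations.** $\|\cdot\|$ is the $L^2(\mathbb R)$ norm, $\int$ is the integral in $x$, and $\iint$ is the integral over $[0,T]\times\mathbb R$. $H^3_{ul}$ is the uniformly local Sobolev space. Unless stated otherwise, $C$, $c_0>0$ and the constants in $O(\cdot)$ depend only on the system. We fix $d_0>0$ with $\lambda^0_{i+1}-\lambda_i^0\ge4d_0$.

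## 2. Construction of the Profile and the Main Result

### 2.1 The wave pattern

Each family receives two labels $a=(i,\pm)$, with $r_a=\pm r_i$, $l_a=\pm l_i$, $\lambda_a=\lambda_i$. The other label of the same family is $a'$. Let $\mathsf S$ be the set of labels $(i,-)$ of the genuinely nonlinear families; these carry the compressive waves. Let $\mathsf D$ be the set of remaining labels. We omit the label when it is fixed.

For $a\in\mathsf D$ put $\partial_r=r\cdot\nabla$, so that $\partial_r\lambda\ge0$. Define $\gamma=l\,\partial_r(\beta r)$ and the corrections $\mathbf g,\mathbf h$ by
$$(A-\lambda)\mathbf g=(B-\beta)r,\qquad (A-\lambda)\mathbf h=\partial_r(\beta r)-\gamma r,\qquad l\mathbf g=l\mathbf h=0. \tag{2.1}$$
Reversing $r$ changes the sign of $\gamma$ and leaves $\mathbf h$ unchanged.

A shock does not decay, so for $a\in\mathsf S$ the corrections must be exact on travelling waves.

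**Lemma 2.1.** *Let $a\in\mathsf S$. There are $C^{10}$ functions $\mathcal U,\mathbf e,\mathbf a\in\mathbb R^d$ and $\Theta\in\mathbb R$ of $(z,n,s)$ near $0\in\mathbb R^{d+2}$ such that the vector fields*
$$H_0=\mathbf e\cdot\partial_z,\qquad H_1=\partial_n,\qquad H_2=\partial_s+\mathbf a\cdot\partial_z,\qquad Y=H_0+\Theta H_1$$
*have the following properties.*

1. *On $\{n=0\}$, $\mathcal U=z$ and $\mathbf a=0$. At the origin, $\mathbf e=r^0$ and $\Theta=0$.*
2. *$\mathcal F=f(\mathcal U)-nB(\mathcal U)Y\mathcal U$ satisfies $Y\mathcal F=(\lambda^0+s)Y\mathcal U$.*
3. *$[H_0,H_1]=0$ and $[H_0,H_2]+\Theta[H_1,H_2]=0$.*
4. *$\phi=l^0z$, $s$ and $q=\mathcal F-(\lambda^0+s)\mathcal U$ are also coordinates. In them $Y=\partial_\phi$ and $\partial^2_\phi n<0$. Moreover $l^0\mathbf e=1$ and $l^0\mathbf a=0$.*

**Proof.** Consider $B(u)u'=f(u)-(\lambda^0+s)u-q$ with small parameters $(s,q)$, as in [MP]. By (H4) the first block determines $u$ from $V^{II}$, and the second block is then an ordinary differential equation.

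Suppose that its linearization has an eigenvalue $i\omega$ with $\omega\ne0$ real, so that $i\omega B^0\xi=(A^0-\lambda^0)\xi$. Pairing with $\mathsf E''(0)\bar\xi$ and taking imaginary parts gives $B^0\xi=0$. Then $\xi=0$ by (H4). The eigenvalue $0$ is simple because $l^0B^0r^0>0$.

Hence there is a one-dimensional center manifold $u=\mathcal U(\phi,s,q)$, $\phi=l^0u$, of any prescribed finite smoothness. Its flow $\phi'=n(\phi,s,q)$ satisfies
$$nB(\mathcal U)\mathcal U_\phi=f(\mathcal U)-(\lambda^0+s)\mathcal U-q .$$
Differentiating at the origin, where $\mathcal U_\phi=r^0$, gives
$$n_\phi=0,\qquad \beta^0n_{\phi\phi}=\nabla\lambda\cdot r^0<0,\qquad \beta^0\,r^0\cdot\partial_qn=-1.$$
It also shows that $(\mathcal U,n,s)$ are coordinates.

Next we divide by $n$. By the Morse lemma, $n=n_0(s,q)-\psi^2$ for a new coordinate $\psi$ replacing $\phi$. By Whitney's theorem [Wh], a $C^{2k}$ function that is even in $\psi$ is a $C^k$ function of $\psi^2$ and the parameters. So, with a finite loss of smoothness, every function equals an affine function of $\psi$, with coefficients depending on $(s,q)$, plus a multiple of $n$. Applying this to $\phi$ and to $\mathcal U$, and eliminating $\psi$, we obtain
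$$\mathcal U=\mathcal U^{(0)}(s,q)+\phi\,\mathcal U^{(1)}(s,q)+n\,\mathcal U^{(2)},\qquad \mathcal U^{(1)}(0)=r^0 .$$

Let $\mathcal H$ be the span of
$$Y=\partial_\phi,\qquad Y_1=\mathcal U^{(1)}\cdot\partial_q,\qquad Y_2=\partial_s-\mathcal U^{(0)}\cdot\partial_q.$$
Since $Y_1n\neq0$, $\mathcal H$ has a frame $H_0,H_1,H_2$ dual to $d\phi,dn,ds$, and $Y=H_0+\Theta H_1$ with $\Theta=n_\phi$. Since $Y$ commutes with $Y_1$ and $Y_2$, the field
$$[H_0,H_j]+\Theta[H_1,H_j]=[Y,H_j]+(H_j\Theta)H_1$$
lies in $\mathcal H$. It annihilates $\phi,n,s$, so it vanishes. This proves (3).

On $\{n=0\}$, varying $s$ with $\mathcal U$ fixed gives the tangent vector $\partial_s-\mathcal U\cdot\partial_q=Y_2-\phi Y_1\in\mathcal H$. This vector must be $H_2$, so $H_2\mathcal U=0$ there. Finally let $z$ be the value of $\mathcal U$ where the $H_1$-orbit meets $\{n=0\}$, and put $\mathbf e=H_0z$, $\mathbf a=H_2z$. Then (1), (2) and (4) follow. ∎

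For $a\in\mathsf S$ put $F=l^0(\mathcal F-\lambda^0\mathcal U)$. Then $YF=s$, and $F=l^0(f(z)-\lambda^0z)$ on $\{n=0\}$. Therefore
$$H_1F=:-\beta,\qquad H_2F=:ng,\qquad H_0F=s+\beta\Theta=O(|z|+|n|). \tag{2.2}$$
For these labels $\beta$ denotes this function of $(z,n,s)$. It equals $\beta_i^0$ at the origin.

Let $u^R(x/t)$ be Lax's solution of the Riemann problem with data $u_\pm$. Its constant states are $u_-=U_0,U_1,\dots,U_d=u_+$, and $\bar\sigma_i$ is the speed of the $i$-th wave when this is a shock or a contact discontinuity. We define waves $\mathcal W_i(t,x)$ joining $U_{i-1}$ to $U_i$.

*Rarefaction wave, possibly of zero strength.* $\mathcal W_i$ is the centered fan.

*Shock.* Take $a=(i,-)$, $\bar s=\bar\sigma_i-\lambda_i^0$ and $\bar q=f(U_i)-\bar\sigma_iU_i$. The strictly concave function $n(\cdot,\bar s,\bar q)$ vanishes at $l_a^0U_{i-1}<l_a^0U_i$. Let $\phi^S$ solve $\phi'=n(\phi,\bar s,\bar q)$ between these values. Then $\mathcal W_i=\mathcal U(\phi^S(x-\bar\sigma_it),\bar s,\bar q)$ is the viscous shock profile.

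*Contact discontinuity.* Let $\mathcal Z'=r_i(\mathcal Z)$ and $\mathcal Z(0)=U_{i-1}$. Orient $r_i$ so that $U_i=\mathcal Z(\alpha)$ with $\alpha\ge0$, and take $a=(i,+)$. Put $\chi=\nabla\lambda_i\cdot\mathbf h$, and let a hat denote composition with $\mathcal Z$. Then $\mathcal W_i=\mathcal Z\big(\phi^C((x-\bar\sigma_it)/\sqrt t)\big)$, where $\phi^C(\xi)$ solves
$$\hat\beta\phi''+\hat\gamma\phi'^2=\Big(\Lambda-\frac\xi2\Big)\phi',\qquad \Lambda=\int_0^\xi\hat\chi(\phi)\phi'^2,\qquad \phi(-\infty)=0,\quad \phi(\infty)=\alpha. \tag{2.3}$$

To solve (2.3), map $\phi'$ to the multiple of $\exp\int_0^\xi\hat\beta^{-1}(\Lambda-\hat\gamma\phi'-\xi/2)$ that has integral $\alpha$. For small $\alpha$ this is a compact continuous map of a set $\{0\le\phi'\le C\alpha e^{-c_0\xi^2},\ \int\phi'=\alpha\}$ into itself. Schauder's theorem gives a solution with $\phi'\geq0$ and $\phi'+|\phi''|\le C\alpha e^{-c_0\xi^2/2}$.

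If the contact curves are straight, as for a polytropic gas, then $\chi=0$ and (2.3) is the nonlinear diffusion wave of [HXY, HWWY].

### 2.2 Construction of the profile

We shall fix $K$ large, then $\rho\le1/K$ small, and take $\delta$ small last. Put
$$\mu=\rho^{3/2},\qquad\kappa=\delta^{-1/2},\qquad \eta=\tfrac\rho2e^{-\rho|x|},\qquad\eta_1=\tfrac12e^{-|x|}.$$
Let $\eta_0$ be a smooth probability density supported in $[-1,1]$.

The unknowns are a wave density $n_a>0$ for each label and a speed parameter $s_a$ for each $a\in\mathsf S$. Write $\theta_a=n_{ax}/n_a$ and $m=\sum_an_a$. For $a\in\mathsf D$, with coefficients evaluated at $z$, set
$$\begin{gathered}c_a=\lambda-\beta\theta-\gamma n+k,\qquad Z_a=nr+n^2\mathbf h,\qquad \tilde Z_a=-cZ_a+\beta nn_x\mathbf h,\\ \mathcal U_a=z+n\mathbf g,\qquad P_a=nr.\end{gathered} \tag{2.4}$$
For $a\in\mathsf S$, take $\mathcal U_a$ from Lemma 2.1 and set
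$$\begin{gathered}\sigma=s-\beta(\theta-\Theta)+gs_x,\qquad c_a=\lambda^0+\sigma+k,\\ Z_a=n\mathbf e+s_x\mathbf a,\qquad\tilde Z_a=-cn\mathbf e+s_t\mathbf a,\qquad P_a=nY\mathcal U.\end{gathered} \tag{2.5}$$
In both cases put $\mathcal F_a=f(\mathcal U_a)-B(\mathcal U_a)P_a$. Let $[\sigma]$ be the truncation of $\sigma$ to $[-\rho,\rho]$, and let $\hat\sigma=\eta_0*[\sigma]$.

Given the solution $u$, the profile $\bar u$ is defined by
$$\begin{cases}
n_{at}+(c_an_a)_x=\Gamma_a:=S_a-\kappa n_an_{a'},\\
s_{at}+\lambda_a^0s_{ax}-s_{axx}=\mu(\hat\sigma_a-s_a),\qquad s_a(0)=0,\\
z_x=\sum_aZ_a,\qquad z(t,-\infty)=u_-,\qquad \bar u=z+\sum_a(\mathcal U_a-z),\\
k_a=-Kl_a^0W,\qquad W=\eta_1*w,\qquad w=u-\bar u.
\end{cases} \tag{2.6}$$
The term $k_a$ is the correction of the speed. The term $\kappa n_an_{a'}$ cancels opposite waves of one family. The heat kernel representation of $s$ gives
$$|s|\le\rho,\qquad |s_t|+|\partial_x^js|\le C\rho\sqrt\mu\quad(1\le j\le4). \tag{2.7}$$

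The sources $S_a$ create the waves produced by interactions. To define them, let $R=z_t-\sum_a\tilde Z_a$. Then $R(t,-\infty)=0$ and
$$R_x=\sum_a(\partial_tZ_a-\partial_x\tilde Z_a)=\sum_a(\partial_zZ_a)R+\sum_aS_a\,\partial_nZ_a+\mathcal Q. \tag{2.8}$$
Here $\mathcal Q$ is what remains after the time derivatives are replaced using (2.6) and $z_t=\sum\tilde Z_a+R$. It contains neither $R$ nor the $S_a$.

For a vector function $\Sigma$ put
$$S_a[\Sigma]=\eta*\Big(\max_i|l_i^0\Sigma|+\tfrac12l_a^0\Sigma\Big),\qquad R[\Sigma]=\rho^{-2}\eta'*\Sigma.$$
Then $\sum_aS_a[\Sigma]r_a^0=\eta*\Sigma$ and $R[\Sigma]_x=\eta*\Sigma-\Sigma$. We take $S_a=S_a[\Sigma]$, where
$$\Sigma=-\mathcal Q-\sum_a(\partial_zZ_a)R[\Sigma]-\sum_aS_a[\Sigma](\partial_nZ_a-r_a^0). \tag{2.9}$$

Introduce the weight $\varpi=\rho\,{\rm sech}(\rho\,\cdot/2)*|z_0'|+\delta\rho\,{\rm sech}(\rho x/2)$. It satisfies
$$\int\varpi\le C\delta,\qquad \|\varpi\|_{L^\infty}\le C\rho\delta,\qquad |\varpi'|\le\rho\varpi/2,\qquad \eta*\varpi\le2\varpi.$$
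If $|z|+m\le\rho^2$, the right side of (2.9) has Lipschitz constant $O(\rho)$ in $L^1$, $L^2$ and $\varpi L^\infty$. So (2.9) has a unique solution. Since $R[\Sigma]$ solves (2.8), it equals $R$. Consequently
$$S_a\ge0,\qquad |S_{ax}|\le\rho S_a,\qquad |R|\le CS_a/\rho,\qquad \int S_a\le C\int|\mathcal Q|. \tag{2.10}$$

At $t=0$ we take $n_a=\varpi+S_a[\Sigma_0]$ and $z=\eta*z_0+R[\Sigma_0]$. The equation $z_x=\sum Z_a$ becomes
$$\Sigma_0=\eta*z_0'-\sum_a(Z_a-n_ar_a^0).$$
For small $\delta$ this is a contraction on a ball $|\Sigma_0|\le C\varpi$, and its solution also satisfies $|\Sigma_0'|\le C\varpi$. Thus, at $t=0$,
$$\varpi\le n_a\le C\varpi,\qquad n_a/\varpi\in W^{3,\infty},\qquad|\theta_a|\le\rho,\qquad\|w\|^2\le C\delta. \tag{2.11}$$

### 2.3 Main result

**Theorem 2.2.** *Assume (H1)–(H4). There is $\delta_0>0$ such that, if (1.2) holds with $\delta\le\delta_0$, then (1.1) has a unique global solution with $u-u_0\in C([0,\infty);H^3)$ and $V_x^{II}\in L^2_{\rm loc}([0,\infty);H^3)$. It satisfies $|u|\le C\sqrt\delta$. Moreover there are $C^1$ shifts $X_i(t)$ with $\dot X_i(t)\to0$, and $X_i\equiv0$ for the rarefaction waves, such that*
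$$\lim_{t\to\infty}\ \sup_{x\in\mathbb R}\Big|u(t,x)-u_--\sum_{i=1}^d\big(\mathcal W_i(t,x-X_i(t))-U_{i-1}\big)\Big|=0. \tag{2.12}$$

**Corollary 2.3.** *The theorem applies to the $7\times7$ system of planar magnetohydrodynamics for a polytropic gas in Lagrangian coordinates, with positive viscosities, resistivity and heat conductivity, near any state where the longitudinal and transverse magnetic fields are both nonzero.*

Indeed, (H1) is classical at such states. Condition (H2) holds with minus the physical entropy and with $u^I$ the specific volume $v$. Along $\ker B$ the velocity, magnetic field and temperature are constant, so $((A-\lambda)\xi)^I=-\lambda\,dv$. This gives (H3) and (H4) for the six nonzero speeds. The pressure varies along $\ker B$, which gives (H3) for the speed zero.

**Remark 2.4.** Condition (1.2) includes small $H^3$ perturbations of every smoothed weak wave pattern. It also allows data of infinite variation, and data that approach $u_\pm$ arbitrarily slowly. The perturbation may be much larger than the waves. On the other hand, we obtain no rate and do not treat strong waves. For the Navier–Stokes–Fourier equations with localized data, [KVW2] needs only $H^1$ perturbations and no shift of the contact wave.

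## 3. Stability Analysis

Section 3.1 states the a priori estimate and collects some lemmas. The profile is estimated in Section 3.2, the perturbation in Section 3.3, and the derivatives in Section 3.4.

### 3.1 Reformulated system

Put $P=\sum_aP_a$. The perturbation satisfies
$$w_t+(f(u)-f(\bar u))_x=\mathcal G_x-\mathcal R, \tag{3.1}$$
where
$$\mathcal G=B(u)u_x-B(\bar u)P,\qquad \mathcal R=\bar u_t+(f(\bar u)-B(\bar u)P)_x .$$
Note that $w=W-W_{xx}$. We also write
$$\bar V=\mathsf E'(\bar u),\qquad G=(V-\bar V)_x^{II},\qquad b_j=l_j(z)W,\qquad\Xi=\sum_{i\ne j}|b_ib_j|.$$
For a fixed label let $D=\partial_t+c\,\partial_x$, $y=\sigma-s$ and $\|h\|_n^2=\iint nh^2$. Define
$$\begin{aligned}
\mathcal M&=\sum_a\Big(\int n_a(0)+\iint S_a\Big),\\
\mathcal N_a&=\|\theta_x\|_n^2+\iint\big(n_x^2+(\partial_r\lambda)n^3\big)&&(a\in\mathsf D),\\
\mathcal N_a&=\rho^{-1/2}\|\sigma_x\|_n^2+\|s_x\|_n^2+\mu\|y\|_n^2+\mu^{-1}\|Ds\|_n^2&&(a\in\mathsf S),\\
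\mathcal X&=\sup_{t\le T}\|w\|^2+\iint\big(|G|^2+|W_x|^2+|W_{xx}|^2+m|W|^2+\Xi^2\big).
\end{aligned}$$
The a priori assumption is
$$\mathcal E(T):=\mathcal M+\sum_a\Big(\mathcal N_a+\sup_{t\le T}\int n_a\theta_a^2\Big)+\mathcal X+\sup_{t\le T}\|u\|^2_{H^3_{ul}}\le C_*\delta. \tag{3.2}$$

**Theorem 3.1 (A priori estimate).** *There are $K,\rho,C_*,\delta_0$, independent of $T$, such that for $\delta\le\delta_0$ the bound (3.2) implies $\mathcal E(T)\le C_*\delta/2$.*

In this section $C_\rho$ may depend on $K$ and $\rho$, but not on $C_*$. The symbol $\lesssim$ allows dependence on all three. The symbol $o(\cdot)$ refers to $\delta\to0$ with all three fixed, uniformly in $T$. It suffices to prove $\mathcal E\le C_\rho\delta+o(\delta)$.

Integrating $(2.6)_1$, and using $n\le\int n|\theta|\le C_*\delta$, we have
$$\sup_t\int m\le\mathcal M,\qquad \kappa\iint n_an_{a'}\le\mathcal M,\qquad |u|+|z|+|w|+|k_a|+\kappa m=o(1). \tag{3.3}$$

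Local existence and uniqueness for (1.1) follow from the usual iteration for the normal form (3.24) below [Ka], after subtracting a mollification of $u_0$. The solution continues while it stays small in $H^3_{ul}$. For the profile we have the following lemma.

**Lemma 3.2.** *System (2.6) has a local solution in which each $n_a/\varpi$ is bounded in $C^{2,1/2}(\mathbb R)$ and bounded away from zero. It continues as long as $u$ exists and (3.2) holds.*

**Proof.** In this proof constants may depend on all parameters and on $T$. The equation for $n$ has the form
$$n_t-\beta n_{xx}=\mathsf a_0n+(\mathsf a_1+\beta_nn_x)n_x+S. \tag{3.4}$$
The $\mathsf a_j$ are regular functions of $z,k,k_x$ and of the $n_b,s_b,s_{bx},s_{bxx}$. Also $|\mathcal Q|\le C\sum_b(n_b+|n_{bx}|+n_{bx}^2+|n_{bxx}|)$.

Convolution with $\eta$ gains a derivative. So the right side of (3.4), divided by $\varpi$, is locally Lipschitz from $(n/\varpi,s)\in C^2\times C^3$ into $C^{0,1/2}$. The function $\hat\sigma$ is locally Lipschitz with values in every $C^j$. Schauder estimates and the contraction principle give a local solution. It has $n\in L^2_tH^3$, which justifies the integrations by parts below.

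Under (3.2), the $n_a$ are bounded in $L^\infty_tH^1\cap L^2_tH^2$, by $n_{xx}=n(\theta_x+\theta^2)$ and Lemma 3.3 below. Differentiating (3.4) and testing with $n_{xxx}$ gives
$$\frac d{dt}\sum\|n_{axx}\|^2\le C\Big(1+\sum\|n_{ax}\|_{L^\infty}^2\Big)\Big(1+\sum\|n_{axx}\|^2\Big).$$
Hence $n_x$ is bounded in $C^{0,1/2}$, and so are the coefficients of (3.4). Since $\|S/\varpi\|_{C^1}\le C\sum\|n_b/\varpi\|_{C^2}$, Schauder estimates, interpolation and Gronwall's inequality bound $n/\varpi$ in $C^{2,1/2}$. The maximum principle and $S\ge0$ give the lower bound. ∎

The ratio $\theta$ need not be small. We measure its excess by
$$\tau_a=(|\theta_a|-\rho)_+\quad(a\in\mathsf D),\qquad \tau_a=(|\sigma_a|-\rho)_+\quad(a\in\mathsf S).$$

**Lemma 3.3.** *For every label, $|\theta|+|c-\lambda^0|\le C(\rho+\tau)$. Moreover,*
$$\|(\rho+\tau)\tau\|_n\le\|\theta^2\|_n\le3\|\theta_x\|_n\qquad(a\in\mathsf D),$$
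$$\|(\rho+\tau)\tau\|_n+\rho\|\hat\sigma-\sigma\|_n\le C\|\sigma_x\|_n\qquad(a\in\mathsf S).$$

**Proof.** For $a\in\mathsf D$ use (2.4) and $\int n\theta^4=-3\int n\theta^2\theta_x$.

For $a\in\mathsf S$, (2.2) and (2.7) give $|\beta\theta+\sigma|\le\rho/2$, and hence the pointwise bound. With $\Psi={\rm sgn}(\sigma)(\rho+\tau)\tau^2$ we obtain
$$c_0\int n(\rho+\tau)^2\tau^2\le-\int n_x\Psi=\int n\Psi_x\le3\int n(\rho+\tau)\tau|\sigma_x|.$$
This bounds the first term.

Next fix $x'$ and let $h(x)=\sqrt{n(x)}\,([\sigma](x)-[\sigma](x'))$. Then $h(x')=0$ and $|h_x|\le C|h|+C\sqrt n(|\sigma_x|+\rho\tau)$. For $|x-x'|\le1$ it follows that $h(x)^2\le C\int_{x-1}^{x+1}n(\sigma_x^2+\rho^2\tau^2)$. Averaging in $x'$ and integrating gives $\|\hat\sigma-[\sigma]\|_n\le C\|\sigma_x\|_n$. Finally $|\sigma-[\sigma]|=\tau$. ∎

The next lemma is the weighted estimate of [Go, HWWY], with the integral of one density as the weight for another. In this form it is also the transversal interaction estimate of [BB].

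We call $\varrho\ge0$ an *$i$-density* if
$$\varrho_t+(\lambda_i^0\varrho+\varphi)_x=\psi,\qquad|\varphi|\le d_0\varrho+\varphi_*,\qquad \varphi_*\ge0.$$
Its size is $\langle\varrho\rangle=\sup_t(\|\varrho\|_{L^1}+\|\varrho\|_{L^\infty})+\iint(|\psi|+\varphi_*)$.

**Lemma 3.4.** *If $\varrho$ is an $i$-density and $\varrho'$ is a $j$-density with $i<j$, then $\iint\varrho\varrho'\le C\langle\varrho\rangle\langle\varrho'\rangle$.*

**Proof.** Integrate in time the inequality
$$\frac d{dt}\int\varrho\int_{-\infty}^x\varrho'\le-2d_0\int\varrho\varrho'+\int(\varphi_*\varrho'+\varphi_*'\varrho)+\int|\psi|\int\varrho'+\int|\psi'|\int\varrho.\qquad∎$$

By Lemma 3.3, $n_{(i,\pm)}$ is an $i$-density with $\varphi_*=Cn\tau^2$ and size $\lesssim\delta$. We use Lemma 3.4 for labels of different families and (3.3) for labels of the same family. Together with Lemma 3.3 and $\kappa m=o(1)$, they give
$$I:=\sum_{a\ne b}n_an_b(1+\tau_a^4+\tau_b^4),\qquad\iint I=o(\delta), \tag{3.5}$$
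$$\iint\kappa n_an_{a'}(\rho+\tau_a+\tau_{a'})^2\le C\rho^2\mathcal M+o(\delta). \tag{3.6}$$
We also have $\iint m|k_{ax}|^2=o(\delta)$. Thus the correction of the speed costs the profile a negligible amount, however large $K$ is.

### 3.2 Estimate on the profile

**Labels in $\mathsf D$.** Write $c=\tilde c-\beta\theta$. Then
$$\tilde c_x=(\partial_r\lambda)n+O\big(n^2+|n_x|+|k_x|+(m-n)\big),$$
$$(n^2)_t+(cn^2-\beta nn_x)_x=-2\beta n_x^2-\tilde c_xn^2+2n\Gamma. \tag{3.7}$$
The Gagliardo–Nirenberg inequality gives $\iint n^4\le C\mathcal M^2\iint n_x^2\lesssim\delta^3$. Integrating (3.7) therefore yields
$$\iint\big(n_x^2+(\partial_r\lambda)n^3+n^4\big)=o(\delta). \tag{3.8}$$

Next,
$$\frac12\frac d{dt}\int n\theta^2+\int\beta n\theta_x^2=\int n\theta_x(\tilde c_x-\beta_x\theta)+\int\Big(\theta\Gamma_x-\frac12\theta^2\Gamma\Big).$$
By (3.5) and (3.8), $\|\tilde c_x-\beta_x\theta\|_n^2=o(\delta)$. By (2.10), $\theta S_x-\theta^2S/2\le\rho^2S/2$. The cancellation term is covered by (3.6). Hence
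$$\sup_t\int n\theta^2+\mathcal N_a\le C\rho^2\mathcal M+o(\delta). \tag{3.9}$$

Finally,
$$\begin{aligned}\partial_tZ_a-\partial_x\tilde Z_a={}&\Gamma r+\big((n^2)_t+(cn^2-\beta nn_x)_x\big)\mathbf h\\&+(n\nabla r+n^2\nabla\mathbf h)Dz-\beta nn_x\nabla\mathbf h\,z_x,\end{aligned}$$
where $Dz=\beta nn_x\mathbf h+R+\sum_{b\ne a}(\tilde Z_b+cZ_b)$ and $|\tilde Z_b|\le Cn_b(1+\tau_b)$. By (3.5), (3.7) and (3.8), this label contributes to $\mathcal Q$ the term $-\kappa nn_{a'}\partial_nZ_a$ and a remainder of size $o(\delta)$ in $L^1_{t,x}$.

**Labels in $\mathsf S$.** Put
$$\mathsf X=\sum\mathsf X^jH_j=nH_0+n_xH_1+s_xH_2,\qquad \mathsf T=\sum\mathsf T^jH_j=-cnH_0+n_tH_1+s_tH_2 .$$
Then $\mathsf Xz=Z_a$, $\mathsf Tz=\tilde Z_a$ and $\mathsf XF=n\sigma$. Also $Dn=\Gamma-nc_x$, and
$$\mathsf X=nY+n(\theta-\Theta)H_1+s_xH_2,\qquad \mathsf T+c\mathsf X=(Dn)H_1+(Ds)H_2. \tag{3.10}$$
Let
$$\mathcal C=n\big((\theta-\Theta)Ds+s_xc_x\big).$$
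Lemma 2.1(3) gives $\sum_{j,j'}\mathsf X^j\mathsf T^{j'}[H_{j'},H_j]=(\mathcal C-s_x\Gamma)[H_2,H_1]$. Hence, for any function $\Phi(z,n,s)$, the chain rule gives
$$\begin{aligned}\partial_t(\mathsf X\Phi)-\partial_x(\mathsf T\Phi)={}&\Gamma H_0\Phi+(\mathcal C-s_x\Gamma)[H_2,H_1]\Phi\\&+\sum_j\partial_z(H_j\Phi)\big(\mathsf X^j(z_t-\tilde Z_a)-\mathsf T^j(z_x-Z_a)\big).\end{aligned} \tag{3.11}$$

The point of Lemma 2.1(3) is that $\mathcal C$ is quadratic in the dissipated quantities. Indeed, $|\theta-\Theta|$ is bounded both by $C(|y|+|s_x|)$ and by $C(\rho+\tau)$. So (2.7) and Lemma 3.3 give
$$\begin{aligned}\iint|\mathcal C|&\le C\mathcal N_a+o(\delta),\\ \iint\tau|\mathcal C|&\le C\|\sigma_x\|_n\big(\|Ds\|_n+\sqrt\mu\|c_x\|_n\big)\le C\rho\mathcal N_a+o(\delta).\end{aligned} \tag{3.12}$$

Taking $\Phi=z$ in (3.11), we see that this label contributes $-\kappa nn_{a'}\partial_nZ_a+O(|\mathcal C|+I)$ to $\mathcal Q$.

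Now take $\Phi=F$. Since $\mathsf TF=-cn\sigma-\beta Dn+ngDs$, we obtain
$$(n\sigma)_t+(cn\sigma)_x=\Pi_x+\mathcal T,\qquad\Pi=n(\beta c_x+gDs), \tag{3.13}$$
where $\mathcal T$ is the right side of (3.11) minus $(\beta\Gamma)_x$. By (2.10) and $m\le\rho^2$,
$$|\mathcal T|\le C\Big\{|\mathcal C|+\rho(1+\tau)S+\kappa nn_{a'}(\rho+\tau+\tau_{a'})+n\sum_{b\ne a}n_b\big((1+\tau+\tau_b)^2+|c_x|\big)\Big\}.$$

Let $\tilde s$ be either $s$ or a constant in $[-\rho,\rho]$, and put $\psi=\sigma-\tilde s$. From (3.13),
$$\frac12\frac d{dt}\int n\psi^2+\frac12\int\Gamma(\sigma^2-\tilde s^2)=-\int\psi_x\Pi-\int n\psi D\tilde s+\int\psi\mathcal T. \tag{3.14}$$
Write $\mathsf r=\rho\mathcal N_a+\rho^2\mathcal M+o(\delta)$. We have $|\psi|\le2\rho+\tau$, and (3.5), (3.6), (3.12) give
$$\iint(2\rho+\tau)|\mathcal T|\le\frac14\iint S\sigma^2+C\mathsf r. \tag{3.15}$$

*Estimate on $\sigma_x$.* Take $\tilde s=0$. Since $c_x=\sigma_x+k_x$ and $\|Ds\|_n^2\le\mu\mathcal N_a\le\mathsf r$,
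$$\sup_t\int n\sigma^2+\iint S\sigma^2+\|\sigma_x\|_n^2\le C\mathsf r. \tag{3.16}$$

*Estimate on $s_x$ and $y$.* Take $\tilde s=s$. We have $Ds=s_{xx}+\mu(\hat\sigma-s)+(\sigma+k)s_x$ and $|\theta|+|\sigma+k|\le C(\rho+|y|)$. After an integration by parts,
$$-\int nyDs\le\int n\Big(-s_x^2+\sigma_xs_x-\mu y^2+\mu|y||\hat\sigma-\sigma|+C(\rho+|y|)|y||s_x|\Big).$$
The last term is absorbed because $\rho^2\ll\mu$ and $|s_x|\le C\rho\sqrt\mu\ll\mu$. Lemma 3.3 and (3.16) then give
$$\|s_x\|_n^2+\mu\|y\|_n^2\le C\mu\|\hat\sigma-\sigma\|_n^2+C\mathsf r\le C\rho^{-1/2}\mathsf r.$$

*Estimate on $Ds$.* Differentiating $(2.6)_2$ gives
$$\frac12\frac d{dt}\int ns_x^2=-\int n(s_{xx}+\theta s_x)\big(s_{xx}+\mu(\hat\sigma-s)\big)+\int n(\sigma+k)s_xs_{xx}+\frac12\int\Gamma s_x^2. \tag{3.17}$$
This controls $\|s_{xx}\|_n$. With (2.7) we obtain
$$\|Ds\|_n^2\le C\mu^2\|\hat\sigma-s\|_n^2+C\rho^2\big(\|s_x\|_n^2+\mu\|y\|_n^2+\mu\mathcal M\big)\le C\mu\rho^{-1/2}\mathsf r.$$

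The three estimates give $\mathcal N_a\le C\rho^{-1/2}\mathsf r$. For small $\rho$ this means $\mathcal N_a\le C\rho^{3/2}\mathcal M+o(\delta)$.

**The total strength.** We have $\partial_nZ_a+\partial_nZ_{a'}=O(\rho)$. Adding the contributions of all labels gives $\iint|\mathcal Q|\le C\rho\mathcal M+o(\delta)$. By (2.10) and (2.11), $\mathcal M\le C\delta+C\rho\mathcal M$. Therefore
$$\mathcal M+\sum_a\Big(\mathcal N_a+\sup_t\int n_a\theta_a^2\Big)\le C\delta. \tag{3.18}$$

**The error of the profile.** We collect the integrable quantities in
$$\begin{aligned}\mathcal D={}&I+\sum_a\Big(S_a/\rho+\kappa n_an_{a'}+mk_{ax}^2+n_a(\tau_a^2+\tau_a^4)\Big)\\&+\sum_{\mathsf S}n\big(\sigma_x^2+s_x^2+y^2+(Ds)^2\big)+\sum_{\mathsf D}\big(n_x^2+n^4+n\theta_x^2+n\theta^4\big).\end{aligned}$$

**Lemma 3.5.** *We have $\iint\mathcal D\le C_\rho\delta$, and*
$$|\bar u_x|+|P_x|+|z_t|+|\bar u_t|\le C(m+\mathcal D),\qquad|\bar u_x-P|^2\le C\mathcal D, \tag{3.19}$$
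$$\mathcal R=-\sum_ak_an_a\big(r_a^0+O(\rho)\big)+O\big(\sqrt{m\mathcal D}+\mathcal D\big). \tag{3.20}$$

**Proof.** The first claim follows from (3.5), (3.8), (3.18) and Lemma 3.3. The bounds (3.19) follow from (2.4), (2.5) and (3.10).

The function $f(\bar u)-B(\bar u)P-f(z)-\sum_a(\mathcal F_a-f(z))$ vanishes when at most one $n_a$ is nonzero. So it is a sum of multiples of $n_an_b$ with $a\ne b$, and its $x$-derivative is $O(I)$. Since $\mathcal U_a-z$ and $\mathcal F_a-f(z)$ are multiples of $n_a$,
$$\mathcal R=\sum_a\mathcal R_a+O(I+|R|).$$
Here $\mathcal R_a$ is $\partial_t\mathcal U_a+\partial_x\mathcal F_a$ computed with $(z_x,z_t)$ replaced by $(Z_a,\tilde Z_a)$ in the chain rule.

For $a\in\mathsf S$ we have $H_2\mathcal U,H_2\mathcal F=O(n)$. So (3.10) and Lemma 2.1(2) give
$$\mathcal R_a=\mathsf T\mathcal U+\mathsf X\mathcal F=-knY\mathcal U+O\big(|\Gamma|+n(|c_x|+|Ds|+|y|+|s_x|+\tau+\tau^2)\big).$$

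For $a\in\mathsf D$, the first equation in (2.1) gives $\mathcal F_a=f(z)+n(\lambda\mathbf g-\beta r)+O(n^2)$. Up to terms of size
$$|\Gamma|+I+n\big(n^2+|n_x|+|k_x|+|\theta_x|+\theta^2\big)+|k|n(n+|\theta|),$$
the two derivatives are
$$\begin{aligned}\partial_t\mathcal U_a&=-(\lambda+k)nr+n_x(\beta r-\lambda\mathbf g)+n^2\big(\gamma r-\lambda\mathbf h-\partial_r(\lambda\mathbf g)\big),\\ \partial_x\mathcal F_a&=\lambda nr+n_x(\lambda\mathbf g-\beta r)+n^2\big(A\mathbf h+\partial_r(\lambda\mathbf g-\beta r)\big).\end{aligned}$$
By the second equation in (2.1), their sum is $-knr$. Since $|\theta|\le\rho+\tau$, (3.20) follows. ∎

### 3.3 Lower order estimate

For a smooth function $\Phi$ write
$$\Phi(u)-\Phi(\bar u)=\Phi'(0)w+N_1+N_2,\qquad N_1=\Phi(z+W)-\Phi(z)-\Phi'(0)W.$$
Then $|N_{1x}|\le o(1)|W_x|+Cm|W|$ and $|N_2|\le o(1)|W_{xx}|+Cm|w|$. Hence
$$\iint\big(|N_{1x}|^2+|N_2|^2\big)=o(\delta). \tag{3.21}$$
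By (H2) and (3.19), we also have $\mathcal G=\big(0,\ \mathsf b(u)G+O(m|w|+\sqrt{\mathcal D})\big)$.

**Transversal components.** Convolve (3.1) with $\eta_1$ and take $\Phi=f$. This gives
$$W_t+(f(z+W)-f(z))_x=E_x-\eta_1*\mathcal R,\qquad E=\eta_1*(\mathcal G-N_2)+N_1-\eta_1*N_1 .$$
Since $|h-\eta_1*h|\le\eta_1*|h_x|$ for any $h$, we have $\iint|E|^2\lesssim\delta$. Multiplying by $l_j(z)$ and expanding $f$ gives
$$b_{jt}+\Big(\lambda_j(z)b_j+\sum_{i,i'}\gamma_{jii'}(z)b_ib_{i'}\Big)_x=E_{jx}+J_j,$$
where the $\gamma_{jii'}$ are smooth and
$$|E_j|\le C(|E|+|W|^3),\qquad|J_j|\le C\big((m+\mathcal D)|W|+m|E|+\eta_1*|\mathcal R|\big).$$
We use $\int|W|^6\le C\|W\|^4\|W_x\|^2$, the bound $\eta_1*|W|\le|W|+\eta_1*|W_x|$, and (3.20). They give
$$\iint\big(E_j^2+b_{jx}^2+|W||J_j|\big)\lesssim\delta.$$

Now multiply the equation by $b_j$. There are three kinds of cubic terms.

- If $i=i'=j$, the term is an $x$-derivative up to $O(m|W|^3)$.
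- If $i=i'\ne j$, it is $O(\Xi|b_x|+m|W|^3)$.
- If $i\ne i'$, it is the derivative of an $O(|b_j|\Xi)$ term, plus $O(\Xi|b_x|)$.

Hence $b_j^2$ is a $j$-density, with $\varphi_*=C(\Xi^2+E_j^2)$ and size $\lesssim\delta$. Lemma 3.4 yields
$$\iint\Xi^2+\sum_{a=(i,\pm)}\ \sum_{j\ne i}\iint n_ab_j^2\lesssim\delta^2. \tag{3.22}$$

**Relative entropy.** Let $\mathsf E(u|\bar u)=\mathsf E(u)-\mathsf E(\bar u)-\bar V\cdot w$, which is comparable to $|w|^2$. The symmetry of $\mathsf E''A$ gives
$$\begin{aligned}\frac d{dt}\int\mathsf E(u|\bar u)={}&-\int\bar V_x\cdot\big(f(u)-f(\bar u)-A(\bar u)w\big)-\int(V-\bar V)_x\cdot\mathcal G\\&+\int\big(V-\bar V-\mathsf E''(\bar u)w\big)\cdot(B(\bar u)P)_x-\int\mathsf E''(\bar u)w\cdot\mathcal R .\end{aligned}$$
Insert Lemma 3.5 and $k_a=-Kl_a^0W$, and use $w=W-W_{xx}$ and $K\rho\le1$. We obtain
$$\frac d{dt}\int\mathsf E(u|\bar u)+c_0\|G\|^2+K\sum_a\int n_a(l_a^0W)^2\le C\int m|W|^2+CK^2\int m|W_{xx}|^2+C\int\mathcal D,$$
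where $C$ does not depend on $K$ or $\rho$.

For $a=(i,\pm)$ we have $|W|^2\le C\big((l_a^0W)^2+\sum_{j\ne i}b_j^2\big)$. We now fix $K$ so large that the terms $n_a(l_a^0W)^2$ on the right are absorbed. The other terms are covered by (3.22), and so
$$\sup_t\|w\|^2+\iint\big(|G|^2+|\mathcal G|^2+m|W|^2\big)\le C_\rho\delta+o(\delta). \tag{3.23}$$

### 3.4 Derivative estimate

We recover the full gradient by Kawashima's compensation argument [Ka]. Put $(h,h')_*=\int h_x\cdot(\eta_1*h')_x$. This form is symmetric, and $(w,w)_*=\|W_x\|_{H^1}^2$.

Let $w_i=l_i^0w$ and $W_i=l_i^0W$. Then
$$\frac d{dt}\int w_iW_{jx}=\int(w_{it}W_{jx}-w_{jt}W_{ix}).$$
The linear part of the flux in (3.1) contributes $(\lambda_j^0-\lambda_i^0)(w_i,w_j)_*$. The terms with $N_1$, $N_2$ and $\mathcal R$ contribute $o(\delta)$ after integration in time, by (3.20) and (3.21). So, for $i\ne j$,
$$\Big|\int_0^T(w_i,w_j)_*\,dt\Big|\le C\sup_t\|w\|^2+C\iint|\mathcal G||W_{xx}|+o(\delta).$$

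Let $\mathsf L=(\mathsf E''(0))^{II}$. Applying (3.21) with $\Phi=V^{II}$ gives
$$\int_0^T(\mathsf Lw,\mathsf Lw)_*\,dt\le C\iint|G||W_x|+o(\delta).$$
Now $\mathsf Lw=\sum w_i\mathsf Lr_i^0$, and $\mathsf Lr_i^0\neq0$ by (H3). The two bounds therefore control each $\int_0^T(w_i,w_i)_*\,dt$. With (3.22) and (3.23) we obtain $\mathcal X\le C_\rho\delta+o(\delta)$.

It remains to bound $u$ in $H^3_{ul}$. Let $\mathsf u=(u^I,V^{II})$. Multiplying (1.1) by $(\partial V/\partial\mathsf u)^T$ gives the normal form [KS]
$$A_0(\mathsf u)\mathsf u_t+A_1(\mathsf u)\mathsf u_x=(0,\mathsf b\,\mathsf u^{II}_x)_x, \tag{3.24}$$
where $A_0$ and $A_1$ are symmetric, and $A_0$ is positive and block diagonal.

Let $\zeta={\rm sech}(\epsilon(x-x_0))$, and let $|\cdot|_j$ be the $H^j$ norm with weight $\zeta$. For $j\le3$, apply $\partial_x^jA_0^{-1}$ to (3.24) and test with $\zeta A_0\partial_x^j\mathsf u$. Since $\|\mathsf u\|_{W^{2,\infty}}=o(1)$,
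$$\frac d{dt}\sum_{j\le3}\int\zeta A_0\partial_x^j\mathsf u\cdot\partial_x^j\mathsf u+c_0|\mathsf u_x^{II}|_3^2\le(C\epsilon+o(1))|\mathsf u|_3^2 .$$
The compensation argument above gives a linear combination $\mathcal I$ of the integrals $\int\zeta\,(l_i^0\partial_x^{j-1}u)(l_{i'}^0\partial_x^ju)$, with $i\ne i'$ and $1\le j\le3$, such that
$$\dot{\mathcal I}+c_0|\mathsf u_x|_2^2\le C|\mathsf u_x^{II}|_3^2+C|\mathsf u|_0^2+(C\epsilon+o(1))|\mathsf u|_3^2.$$
Add a small multiple of this inequality to the previous one, and fix $\epsilon$ small. We obtain a functional $\mathcal E_3$, equivalent to $|\mathsf u|_3^2$, with $\dot{\mathcal E}_3+c_0\mathcal E_3\le C|\mathsf u|_0^2$. Taking the supremum over $x_0$ gives
$$\sup_t\|u\|^2_{H^3_{ul}}\le C\delta+C\sup_t\big(\|w\|^2+\|\bar u\|_{L^\infty}^2\big)\le C_\rho\delta+o(\delta).$$
Together with (3.18) and the bound on $\mathcal X$, this proves Theorem 3.1. ∎

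## 4. The Proof of the Main Result

By Theorem 3.1, Lemma 3.2 and continuity, the solution and the profile are global, and all estimates of Section 3 hold with $T=\infty$. It remains to prove (2.12). From now on $K,\rho,\delta$ are fixed and $o(1)$ refers to large time.

### 4.1 Separation of the families

Let $\zeta$ increase linearly from $0$ to $1$ on $[0,1]$ and be constant elsewhere. For any Lipschitz curve $x_*(t)$,
$$\frac d{dt}\int\zeta(x-x_*)n\le\int_{x_*}^{x_*+1}n(c-\dot x_*)_++\int|\Gamma|. \tag{4.1}$$
If $\dot x_*=\lambda^0+d_0/4$, the right side is at most $\int(Cn\tau^2+|\Gamma|)$, which is integrable in time. Start such a line at a late time and far to the right, and argue in the same way on the left. This gives
$$\int_{|x-\lambda_a^0t|\ge d_0t/2}n_a\to0. \tag{4.2}$$
Since $\int n\theta^2$ is bounded, $n_a\to0$ uniformly in the same region. We write $\mathcal K_i=\{|x-\lambda_i^0t|\le d_0t\}$.

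For $a\in\mathsf D$, the norm $\|n\|$ has a limit by (3.7). Also $\|n\|^6\le C\|n_x\|^2$ is integrable in time. Hence $\|n\|\to0$, and so $\|n\|_{L^\infty}\to0$.

Similarly, $\|W\|_{L^\infty}^4\le C\|W_x\|^2$ is integrable in time, and $\|W_t\|_{L^\infty}\le C+C\int\mathcal D$. Thus $W\to0$ uniformly. Since $w=W-W_{xx}$ is bounded in $C^{0,1/2}$, interpolation gives
$$\|u-\bar u\|_{L^\infty}\to0. \tag{4.3}$$

To identify the intermediate states we use the theorem of Bressan and Guerra [BG]: *under (H1), for a system with a strictly convex entropy, an entropy weak solution in $C([0,1];L^1)$ whose variation is sufficiently small at all times is determined by its initial value.*

Consider $u^L(t,x)=u(Lt,Lx)$ as $L\to\infty$. It differs from $z(Lt,Lx)$, whose variation is at most $C\delta$, by $O(L^{-1/2})$ in $L^2$. Its time derivative is bounded in $W^{-1,\infty}$. So the family is precompact in $C([0,1];L^1_{\rm loc})$.

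Since $Bu_x=\mathcal G+O(m)$, the rescaled viscous flux tends to zero in $L^2$. Every limit is therefore an entropy solution with Riemann data $u_\pm$. By (4.2) it equals $u_\pm$ for large $|x|$. We join it to the state $0$ by two distant Riemann fans, do the same with $u^R$, and apply [BG]. The limit is $u^R$, so
$$z(t,t\,\cdot)\to u^R\quad\text{in }L^1_{\rm loc}. \tag{4.4}$$

By (4.2)–(4.4), both $z$ and $u$ converge uniformly to the states $U_j$ outside the regions $|x-\lambda_i^0t|\le d_0t/2$. It is now enough to prove that $u-\mathcal W_i(t,x-X_i)\to0$ uniformly in each $\mathcal K_i$. Fix $i$, write $\lambda=\lambda_i(z)$, and let $m^\perp=m-n_{(i,+)}-n_{(i,-)}$. By (4.2), $\int_{\mathcal K_i}m^\perp\to0$.

**Lemma 4.1.** *Let $a=(i,\pm)\in\mathsf D$, and let the $i$-th wave be a shock or a contact discontinuity. Suppose that, for each $\epsilon>0$ and both signs, $\pm(\lambda-\bar\sigma_i)\le o(1)$ uniformly on $\mathcal K_i\cap\{\pm(x-\bar\sigma_it)\ge\epsilon t\}$. Then $\int_{|x-\bar\sigma_it|\ge\epsilon t}n_a\to0$ for each $\epsilon>0$.*

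**Proof.** Use (4.1) with the line of slope $\bar\sigma_i+\epsilon$ that starts at $x=(\lambda_i^0+d_0/2)T$ at a late time $T$. Along this line,
$$n(c-\dot x_*)_+\le n(|c-\lambda|-\epsilon/2)_+\le C_\epsilon\, n(\theta^4+n^3+k^2),$$
which is integrable in space and time. The initial mass to the right of the line is small by (4.2). So the mass in $x\ge(\bar\sigma_i+2\epsilon)t$ tends to zero. The left side is symmetric. ∎

### 4.2 Genuinely nonlinear families

Write $p=n_{(i,+)}$ and $n=n_{(i,-)}$. Then
$$c_0p-C(n+m^\perp)\le\lambda_x\le-c_0n+C(p+m^\perp). \tag{4.5}$$
We first prove a version of Oleinik's inequality:
$$\int(p-C/t)_+\to0. \tag{4.6}$$

We have $p_t+((\lambda+\tilde k)p)_x=(\beta p_x)_x+\Gamma$ with $\tilde k=k-\gamma p$. By (3.8) and (3.23), $\iint p\tilde k^2<\infty$. Let $h_0=2/c_0$. Take a smooth convex $\Psi$ that vanishes on $[0,h_0]$ and has slope $1$ beyond $2h_0$. Put $\Psi_*(h)=h\Psi'-\Psi$ and $J=t^{-1}\int\Psi(tp)$. The diffusion absorbs the term containing $\tilde kp_x$, and we find
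$$\dot J\le\int\frac{\Psi_*(tp)}t\Big(\frac1t-\lambda_x\Big)+C\int p\tilde k^2+\int|\Gamma|.$$
Here $0\le\Psi_*\le h$ and $h\Psi_*\ge h_0\Psi$. Also $1/t\le c_0p/2$ wherever $\Psi_*(tp)\ne0$. By (4.5) and (3.5), $\dot J+J/t$ is bounded above by an integrable function. Hence $J\to0$, which is (4.6).

Consider an interval $[\xi_1t,\xi_2t]\subset\mathcal K_i$ that avoids the shock ray, if there is one. The function $\lambda_i(u^R)$ is nondecreasing near $[\xi_1,\xi_2]$. Integrate the upper bound in (4.5) over slightly larger intervals and average over their endpoints. By (4.4) and (4.6),
$$\limsup_{t\to\infty}\int_{\xi_1t}^{\xi_2t}m\le C(\xi_2-\xi_1).$$
Since $|z_x|\le Cm$, the convergence in (4.4) is uniform on such intervals.

**Rarefaction wave.** Here this applies to all of $\mathcal K_i$. The mass of $n$ on unit intervals tends to zero uniformly, so $\|n\|_{L^\infty}\to0$. By (4.3), $u-\mathcal W_i\to0$ uniformly in $\mathcal K_i$.

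**Shock.** The Lax inequalities allow us to apply Lemma 4.1 to $p$. With (4.6) this gives $\int p\to0$. Then (4.5) gives
$$\int_{|x-\bar\sigma_it|\ge\epsilon t}n\to0\qquad\text{for each }\epsilon>0. \tag{4.7}$$

Let $\psi=\sigma-\bar s$. By (3.14)–(3.16), $\int n\psi^2$ has an integrable time derivative, so it has a limit. To find the limit, put $\zeta=\tanh((x-\bar\sigma_it)/T)$. By (3.13),
$$\frac d{dt}\int\zeta n\psi=\frac1T\int(1-\zeta^2)\big(n\psi^2+n\psi k-\Pi\big)+\int\zeta(\mathcal T-\bar s\Gamma).$$
Integrate over $[T,2T]$ and let $T\to\infty$. The boundary terms vanish by (4.7). The terms with $k$, $\Pi$, $\mathcal T$ and $\Gamma$ vanish because $nk^2$, $\Pi^2/n$, $\mathcal T$ and $\Gamma$ are integrable in space and time. Finally $\int\zeta^2n\psi^2\le C\int n(\zeta^2+\tau^2)$ has vanishing time average. So the limit is zero.

The functions $\int ny^2$ and $\int ns_x^2$ are integrable in time. By (3.14) and (3.17), their derivatives are bounded above by integrable functions, so they also tend to zero. We conclude that
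$$\int n\big((s-\bar s)^2+y^2+s_x^2\big)\to0. \tag{4.8}$$
In particular $\sup_x n|s-\bar s|\le\int n(|\theta||s-\bar s|+|s_x|)\to0$.

By (3.10) and Lemma 2.1(2),
$$|\partial_x(\mathcal F-\bar\sigma_i\mathcal U)|\le Cn(|s-\bar s|+|y|+|s_x|)+C(p+m^\perp).$$
Integrating from the left end of $\mathcal K_i$ gives $\mathcal F-\bar\sigma_i\mathcal U=\bar q+o(1)$ uniformly in $\mathcal K_i$. Replacing $s$ by $\bar s$ changes $\mathcal U$ and $\mathcal F$ by $O(n|s-\bar s|)=o(1)$. So, in the coordinates of Lemma 2.1(4), the point $(z,n,\bar s)$ is $(\phi,\bar s,\bar q+o(1))$ with $\phi=l_{(i,-)}^0z$. Therefore, in $\mathcal K_i$,
$$u=\mathcal U(\phi,\bar s,\bar q)+o(1),\qquad\phi_x=n(\phi,\bar s,\bar q)+o(1)+O(p+m^\perp).$$

Up to a uniform error $o(1)$, the function $\phi$ increases between the two limits of $\phi^S$. Choose $X_i=o(t)$ with $\phi(t,\bar\sigma_it+X_i)=\phi^S(0)$. Gronwall's inequality gives $\phi(t,\bar\sigma_it+X_i+\cdot)\to\phi^S$ on compact sets. Monotonicity makes the convergence uniform in $\mathcal K_i$.

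It remains to improve the shift. Since $u$ is uniformly Lipschitz, any limit of its translates along the shock is a solution of (1.1) of the form $\mathcal W_i(t,x-X(t))$. The equation forces $X$ to be constant. Hence $\sup_{|h|\le1}|X_i(t+h)-X_i(t)|\to0$. After interpolating between integer times and smoothing, we may assume $X_i\in C^1$ and $\dot X_i\to0$.

### 4.3 Linearly degenerate families

Write $n_\pm=n_{(i,\pm)}$, and put
$$\nu=n_++n_-,\qquad \phi=\int_{-\infty}^x(n_+-n_-),\qquad \Gamma_*(t)=\int(|\Gamma_+|+|\Gamma_-|).$$
Take $\beta,\gamma,\chi,k$ from the label $(i,+)$. By (2.4),
$$z_x=\phi_xr_i(z)+O(\nu^2+m^\perp),\qquad\lambda_x=\chi(z)\phi_x^2+O(n_+n_-+m^\perp), \tag{4.9}$$
$$\phi_t+\lambda\phi_x=\beta\phi_{xx}+\gamma\phi_x^2+O(n_+n_-+\nu|k|+\Gamma_*), \tag{4.10}$$
$$\nu_t+(\lambda\nu+\mathsf j)_x=(\beta\nu)_{xx}+\Gamma_++\Gamma_-,\qquad|\mathsf j|\le C\nu(m+|k|). \tag{4.11}$$
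Gronwall's inequality in (4.9) gives $z=\mathcal Z(\phi)+o(1)$ uniformly in $\mathcal K_i$, and the same holds for $u$. In particular $\phi(t,\infty)\to\alpha$, and $\lambda\to\bar\sigma_i$ in $\mathcal K_i$.

Define $X$ by $\dot X=\lambda(t,X)$ and $X(0)=0$, and set $X_i=X-\bar\sigma_it$. Then $\dot X_i\to0$. By Lemma 4.1, the mass of $\nu$ concentrates within distance $o(t)$ of $X$. We first improve this distance to $O(\sqrt t)$.

**Lemma 4.2.** *With $C$ now allowed to depend on the fixed parameters, for $M,T\ge1$,*
$$\sup_{1\le L\le d_0T}\frac1L\int_T^\infty\!\!\int_{|x-X|\le L}m^\perp\to0\quad(T\to\infty),\qquad\int_0^T\!\!\int\nu^2\le C\sqrt T, \tag{4.12}$$
$$\limsup_{t\to\infty}\int_{|x-X|\ge M\sqrt t}\nu\le C/M. \tag{4.13}$$

**Proof.** Let $b$ be a label of a faster family, and let $\zeta$ decrease linearly from $1$ to $0$ on $[-1,1]$. Then
$$\frac d{dt}\int\zeta\Big(\frac{x-X}L\Big)n_b+\frac{c_0}L\int_{|x-X|\le L}n_b\le\int(Cn_b\tau_b^2+|\Gamma_b|).$$
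The weighted integral at time $T$ is $o(1)$ by (4.2). Slower families are symmetric. This proves the first claim.

Next let $L=\sqrt T$. Take $\zeta(\xi)=|\xi|-\xi^2/2$ for $|\xi|\le1$ and $\zeta=1/2$ otherwise, and put
$$J=L\int_{\mathbb R^2}\zeta\Big(\frac{x-x'}L\Big)\nu(x)\nu(x')\,dx\,dx'.$$
Let $\nu_L$ be the average of $\nu$ over $[x-L,x+L]$. The corner of $\zeta$ at $0$, together with (4.9) and (4.11), gives
$$\dot J\ge4\int\beta\nu^2-O(\delta)\int\nu^2-\frac CL-C\int\nu(m^\perp+|k|)-CL\Big(\Gamma_*+\int\nu_Lm^\perp\Big).$$
The function $\nu_L$ is an $i$-density whose size is bounded uniformly in $L$. So $\iint\nu_Lm^\perp\le C$ by Lemma 3.4. Since $0\le J\le CL$ and $\iint\nu k^2<\infty$, the second claim follows.

Finally let $L=M\sqrt T$. Take $\zeta$ smooth, zero near $0$ and equal to $1$ outside $[-1,1]$. Then
$$\frac d{dt}\int\zeta\Big(\frac{x-X}L\Big)\nu\le\frac C{L^2}+\frac CL\int_{|x-X|\le L}(\nu^2+m^\perp+\nu|k|)+C\Gamma_* .$$
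Integrate from $L/d_0$ to $T$. The initial value is $o(1)$ by Lemma 4.1, so (4.12) gives (4.13). ∎

We now compare $\phi$ with the diffusion wave. For $t\ge1$ put
$$\xi=\frac{x-X}{\sqrt t},\qquad\varphi=\phi^C(\xi),\qquad v=\phi-\varphi,\qquad\Delta=\lambda-\dot X-t^{-1/2}\Lambda(\xi).$$
By (2.3) and (4.10),
$$\begin{aligned}v_t+\lambda v_x+\Delta\varphi_x={}&\beta v_{xx}+(\beta-\hat\beta(\varphi))\varphi_{xx}+\gamma\phi_x^2-\hat\gamma(\varphi)\varphi_x^2\\&+O(n_+n_-+\nu|k|+\Gamma_*).\end{aligned} \tag{4.14}$$
Let $\omega=\omega_0(\xi/M)$, where $\omega_0$ is smooth, even, nonincreasing in $|\xi|$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
$$\mathcal A=\int\omega v^2,\qquad\mathcal B=\int\omega v_x^2,\qquad\mathsf q=v_x^2+|v_x|\varphi_x+|v|\varphi_x^2 .$$

We write $F_M(t)$ for any nonnegative function with $\limsup_{T\to\infty}T^{-1/2}\int_1^TF_M\le C/M$. By (4.12), (3.5) and (3.23), the following functions are of this kind:
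$$(M^{-1}+o(1))\Big(t^{-1/2}+\int\nu^2\Big),\qquad\int_{\omega>0}m^\perp,\qquad\int(n_+n_-+\nu|k|),\qquad M\sqrt t\,\Gamma_* .$$

Multiply (4.14) by $\omega v$ and integrate. By (4.13), $|v|\le C/M$ on $\{\omega<1\}$ for large $t$. So the terms containing a derivative of $\omega$ are bounded by $F_M$.

On the support of $\omega$, each of $\beta,\gamma,\chi$ differs from its value at $\mathcal Z(\varphi)$ by $O(|v|)+o(1)$. Since $\Delta(t,X)=0$ and $\omega$ decreases away from $X$, (4.9) gives
$$\|\omega\Delta\|_{L^\infty}\le\int\omega|\Delta_x|\le O(1)\int\omega\mathsf q+F_M .$$
Altogether,
$$\dot{\mathcal A}+c_0\mathcal B\le O(1)\Big\{\int\omega\big(|v|\mathsf q+v^2|\varphi_{xx}|\big)+\int\omega|v|\varphi_x\int\omega\mathsf q\Big\}+F_M .$$

We have $|v|+\int\varphi_x=O(\delta)$, $\varphi_x=O(\delta t^{-1/2})$ and $\varphi_{xx}=O(\delta/t)$. By the Cauchy–Schwarz inequality, the expression in braces is $O(\delta)(\mathcal B+\mathcal A/t)$. Hence
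$$\dot{\mathcal A}+\frac{c_0}2\mathcal B\le\frac{\mathcal A}{4t}+F_M,\qquad\text{and so}\qquad\limsup_{T\to\infty}T^{-1/2}\Big(\mathcal A(T)+\int_1^T\mathcal B\Big)\le\frac CM. \tag{4.15}$$
Letting $M\to\infty$ shows that $\phi(t,X+\sqrt t\,\cdot)\to\phi^C$ in $L^2_{\rm loc}$.

Since $\varphi_x\ge0$, we have $n_-^2\le v_x^2+2n_+n_-$. Thus (4.15) also gives $\int_1^T\int_{|\xi|\le M_0}n_-^2=o(\sqrt T)$ for every $M_0$. The mass $\int n_-$ has a limit. If the limit were positive, (4.13) would bound this double integral below by a positive multiple of $\sqrt T$ for large $M_0$. Therefore $\int n_-\to0$.

It follows that $\phi$ increases from $0$ to $\alpha$, up to a uniform error $o(1)$. Since $\phi^C$ is continuous and has the same limits, the convergence in $L^2_{\rm loc}$ is in fact uniform. So $u-\mathcal W_i(t,x-X_i)\to0$ uniformly in $\mathcal K_i$.

**Proof of Theorem 2.2.** Global existence and the bound on $u$ follow from Theorem 3.1. Section 4.1 gives (2.12) outside the cones $\mathcal K_i$. Inside $\mathcal K_i$, each wave $\mathcal W_j$ with $j\ne i$ converges uniformly to one of its end states, and Sections 4.2 and 4.3 give (2.12) there. ∎
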